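\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbf R}\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}
\newcommand{\cA}{\mathcal A}\newcommand{\cL}{\mathcal L}\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}\DeclareMathOperator{\Min}{Min}

\title[Property RD and mesoscopic rank]{Property RD for non-proper actions on CAT(0) 2-complexes, and the mesoscopic rank of braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finitely generated group acting on a finite product of CAT(0) 2-complexes with finitely many shapes has property RD if and only if its vertex stabilizers have property RD uniformly. The action need not be proper or cocompact, and the complexes need not be locally finite. It follows that the virtual braid groups have property RD.

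We also prove that, for every $n\geq 4$, the Brady complex of the braid group $B_n$ contains exponentially many flat balls which lie in no flat, and so does every CAT(0) structure of dimension $n-1$ on $B_n$.
\end{abstract}

\maketitle

\section{Introduction}

Let $B_n$ be the braid group on $n$ strings, with Artin generators $\sigma_1,\dots,\sigma_{n-1}$ and center $\langle z\rangle$. It acts freely and cocompactly on a piecewise Euclidean complex $Y_n$ of dimension $n-1$, due to Brady \cite{Brady}. This complex is CAT(0) for $n\leq 7$ \cite{BMc,HKS,Jeong}, and $Y_4$ is the product of a line with a complex of equilateral triangles.

Barr\'e and Pichot \cite{BP} used this splitting to show that $B_4$ and $B_4/\langle z\rangle$ have property RD and exponential mesoscopic rank. We extend both results.

\subsection{Property RD}
A countable group $G$ with a length $|\cdot|$ has \emph{property RD}, with polynomial $P$, if
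\[
\|f*g\|_2\leq P(r)\|f\|_2\|g\|_2
\]
for all finitely supported $f,g$ such that $f$ is supported on elements of length at most $r$. For finitely generated groups the default length is the word length. By a \emph{2-complex} we mean a CAT(0) simplicial complex of dimension at most 2 whose simplices are Euclidean and fall into finitely many isometry classes.

Here is the first main result.

\begin{theorem}\label{th1}
Let a countable group $G$ with a length $|\cdot|$ act by simplicial isometries on 2-complexes $X_1,\dots,X_k$. Assume that $d(o_i,go_i)=O(1+|g|)$ for some points $o_i\in X_i$, as is always the case for a word length. The following are equivalent:
\begin{enumerate}
\item $G$ has property RD;
\item the stabilizers of the vertices of $X_1\times\dots\times X_k$ have property RD for the restriction of $|\cdot|$, with a common polynomial.
\end{enumerate}
\end{theorem}

Condition (2) holds when the stabilizers have bounded order. This is so for $B_4/\langle z\rangle$ acting on the 2-dimensional factor of $Y_4$, and for $B_4$ acting on that factor and, by the exponent sum, on a line. We thus recover \cite[Theorem 1]{BP}. Since infinite stabilizers are allowed, Theorem \ref{th1} also applies to groups of arbitrarily large dimension.

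\begin{corollary}\label{c2}
Let $A$ be an Artin group with finite generating set $S$ and labels $m_{st}$. Write $A_T$ for the subgroup generated by $T\subset S$.
\begin{enumerate}
\item $A$ has property RD if and only if $A_T$ has it for every $T$ spanning no label $\infty$.
\item Suppose that $S=S_1\sqcup\dots\sqcup S_m$, with all labels between different parts at least 4. Then $A$ has property RD if and only if every $A_{S_i}$ has it.
\item The virtual braid group $VB_n\supset B_n$ has property RD for every $n$.
\end{enumerate}
\end{corollary}

The proof relies on links being graphs. We do not obtain property RD for CAT(0) complexes of higher dimension other than products.

\subsection{Braid groups as groups of intermediate rank}
Let $\varphi_O(r)$ be the number of top-dimensional flat balls of center $O$ and radius $r$ which lie in no flat (see Section \ref{s5}). The second main result is the following.

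\begin{theorem}\label{meso}
Let $n\geq4$ and let $Y$ be either
\begin{enumerate}
\item[(a)] a locally finite piecewise Euclidean CAT(0) complex of dimension $n-1$ with a proper cocompact isometric action of $B_n$, or
\item[(b)] the Brady complex $Y_n$.
\end{enumerate}
There are $O\in Y$ and $c>0$ such that $\varphi_O(r)\geq e^{cr}$ for all large $r$. In case (b), $O$ can be any vertex.
\end{theorem}

In particular $B_5$, $B_6$ and $B_7$ have exponential mesoscopic rank. Case (b) holds for every $n$, without assuming that $Y_n$ is CAT(0). However, the definition of mesoscopic rank for a group asks for a CAT(0) space, and we do not construct one for $n\geq8$.

\section{Property of rapid decay}

Property RD was found by Haagerup for free groups and developed by Jolissaint \cite{Jol}; see \cite{Chat} for a survey. In dimension 2 it was proved for $\tilde A_2$-buildings by Ramagge, Robertson and Steger \cite{RRS}, and for proper actions on complexes of equilateral triangles by Barr\'e and Pichot \cite{BPrd}. Behrstock and Minsky \cite{BM} proved it for mapping class groups, hence for all $B_n$. Ciobanu, Holt and Rees \cite{CHR} treated many Artin groups of large type. Results reducing property RD to subgroups are known for relatively hyperbolic groups \cite{DS}, for extensions \cite{Gar}, and for graphs of groups with controlled distortion \cite{CG}.

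Recently Ma, Tiwari and Yu \cite{MTY} proved a subexponential form of property RD for CAT(0) groups of finite asymptotic Assouad--Nagata dimension. Inequality \eqref{upper} below is a relative version of their Lemma 2.2, and the coset decomposition in its proof is the one of \cite{DS,Gar}. Lemma \ref{split}(b) is a variant of the Cotlar--Stein lemma for nonnegative matrices.

\section{Proof of Theorem \ref{th1}}

Only (2)$\Rightarrow$(1) needs a proof. The plan is to show that a polynomial fraction of the norm of a convolution power is carried by walks which surround one and the same point. This point is reached in a bounded number of rounds, each of which widens the angle under which the walks are seen.

\subsection{Links, forks and guides}
Fix a 2-complex $X$. The letter $C$ denotes constants depending only on $X$. We use the following facts from \cite[I.7, II.5]{BH}.

The link $\Lambda_p$ of a point $p$ is a metric graph of girth at least $2\pi$. So its reduced (non-backtracking) paths of length at most $\pi$ are geodesics. We write $\bar x\in\Lambda_p$ for the direction of $[p,x]$; then $\angle_p(x,y)=\min(\pi,d(\bar x,\bar y))$. Barycentric coordinates are Lipschitz functions on $X$. If the nonzero coordinates of $p$ are at least $t$, then the ball $B(p,t/C)$ is a ball in the Euclidean cone over $\Lambda_p$. A geodesic of length at most 1 meets at most $C$ open simplices.

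A \emph{node} of $\Lambda_p$ is the direction of an edge of $X$. A \emph{germ} at $u\in\Lambda_p$ is a way of leaving $u$; only nodes can have more than two. The semigroup generated by $\pi$ and the angles of $X$ is discrete, so we can fix a small $\theta>0$ such that:
\begin{itemize}
\item[(D1)] distinct nodes are more than $100\theta$ apart;
\item[(D2)] a distance between nodes which is within $100\theta$ of $\pi$ equals $\pi$;
\item[(D3)] a nontrivial cyclically reduced loop of length at most $2\pi+100\theta$ has length $2\pi$.
\end{itemize}
Fix also $\eps\in(0,1)$ such that barycentric coordinates vary by less than $1/3$ over distances at most $3\eps$.

The \emph{hull} $P(W)$ of a finite set $W\subset X$ is the set of $p$ such that no point is strictly closer than $p$ to every element of $W$. It increases with $W$ and contains the segments between points of $W$. Let $\cV(W)$ be the set of vertices whose coordinate is at least $1/3$ at some point within $2\eps$ of $P(W)$.

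\begin{lemma}\label{hull}
If $W$ has diameter at most $R$, with $R\geq2$, then $|\cV(W)|\leq R^{C|W|}$.
\end{lemma}

\begin{proof}
The hull lies within $2R$ of each point of $W$. Suppose that $p,p'\in P(W)$ are $\eps/2$-separated and that $|d(p,w)^2-d(p',w)^2|<\eps^2/16$ for all $w\in W$. Then their midpoint is closer than $p$ to every $w$, which is absurd. So $P(W)$ is covered by $(CR^2)^{|W|}$ balls of radius $\eps/2$. Each element of $\cV(W)$ has a nonzero coordinate at one of their centers.
\end{proof}

The \emph{aperture} $a_p(W)$ is $\infty$ if $d(p,P(W))\leq2\eps$, and is $\max_{w,w'\in W}\angle_p(w,w')$ otherwise. It increases with $W$. When it is finite, the directions of $W$ lie in the open ball of radius $\pi/2$ about the direction of a closer point. They then span a convex subtree $\tau_p(W)\subset\Lambda_p$, of diameter $a_p(W)<\pi$.

A \emph{step} from $p$ is a straight segment in a simplex, maximal subject to having length at most $\eps$. We divide every geodesic into steps, starting from its origin, and call the division points \emph{checkpoints}. Two geodesics with the same origin can separate only at a checkpoint. There is $N$ such that a geodesic made of more than $N$ steps has length greater than 1.

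At an interior point of a step $[p,p']$, the link is a union of arcs of length $\pi$ joining the two directions of the step. We call these arcs \emph{sides}. They correspond bijectively to the germs at the forward direction in $\Lambda_p$, and also to the germs at the backward direction in $\Lambda_{p'}$.

\begin{lemma}\label{transport}
Let $[p,p']$ be a step, and let $0<\angle_p(p',x)<\pi$. The function $\ell_x(m)=\pi-\angle_m(p,x)$, extended by $\ell_x(p)=\angle_p(p',x)$, is continuous and nondecreasing on $[p,p']$, with values in $(0,\pi)$. The side through which $\bar x$ is reached is constant along the step.
\end{lemma}

\begin{proof}
By the first variation formula, $-\cos\ell_x$ is the derivative of the convex function $d(\cdot,x)$, whose one-sided derivatives agree at interior points. This gives continuity and monotonicity. If $\ell_x(m)=\pi$, then $[m,x]$ runs back along the step through $p$, which is excluded.

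Let $m'$ be a point of the step close to $m$, in direction $u$. Inside a conical ball about $m$, the geodesic $[m',x]$ lies in the flat sector over an arc from $u$ to a point close to $\bar x$. This arc leaves $u$ by the same germ as $[u,\bar x]$. So the side is locally constant.
\end{proof}

A \emph{2-fork} $(u;x,y)$ at $p$ consists of points with $\angle_p(x,y)<\pi$ and an interior point $u$ of the arc $[\bar x,\bar y]$. A \emph{3-fork} consists of a direction $u$ and three points, any two of which form a 2-fork with $u$. In that case $u$ is a node. The \emph{legs} of a fork are the distances from $u$ to the directions of its points.

\begin{lemma}\label{guide}
Consider a fork at $p$ with direction $u$, points in $W$, and legs at least $A\geq0$. Let $\beta\leq2A+100\theta$ and assume $a_p(W)<\beta$. There is a geodesic, called the \emph{guide}, which leaves $p$ in direction $u$ and ends at its first checkpoint of aperture at least $\beta$. Its length is at most $\max_{w\in W}d(p,w)+1$.

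At every intermediate checkpoint, with backward and forward directions $b$ and $u'$, the same points form a fork with $u'$, with legs at least $A$. Moreover, for any two of these points $x,y$:
\begin{enumerate}
\item $u'$ is the only point of $[\bar x,\bar y]$ at distance at least $\pi$ from $b$;
\item $b$ is joined to $u'$ by two geodesics of length $\pi$, whose initial and final germs are those leading to $\bar x$ and to $\bar y$ respectively.
\end{enumerate}
\end{lemma}

When $a_p(W)\geq\beta$ we let the guide be the point $p$.

\begin{proof}
Take the step $[p,p']$ in direction $u$. It misses $P(W)$, hence misses $[x,y]$. As $x$ and $y$ stay on different sides, $\ell_x+\ell_y$ never takes the value $\pi$, and so it stays below $\pi$.

Assume $a_{p'}(W)<\beta$. In $\Lambda_{p'}$ the path from $\bar x$ through $b$ to $\bar y$ is reduced, of length $2\pi-\ell_x-\ell_y>\pi$. With the arc $[\bar x,\bar y]$ it forms a nontrivial loop of length less than $2\pi-2A+\beta$. By (D3), its cyclic reduction is a cycle of length $2\pi$. This cycle passes through $b$, since the arc does not.

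Let $u'$ be the antipode of $b$ in the cycle. It lies on neither $[b,\bar x]$ nor $[b,\bar y]$, so it is interior to $[\bar x,\bar y]$. Every other point of that arc lies on the cycle or on one of these two segments. This gives (1) and (2), and $d(u',\bar x)\geq\ell_x\geq A$.

For a 3-fork, each point of the subtree spanned by the three directions belongs to at least two of the three arcs. Hence, by (1), the three pairs give the same $u'$.

We continue in direction $u'$. At every intermediate checkpoint $m$ one of $\ell_x,\ell_y$, say $\ell_x$, is less than $\pi/2$. Thus $d(p,m)\leq d(p,x)$, and the process ends.
\end{proof}

\subsection{Families of walks}
Let $V$ be a finite set, with a map to a ball $B(o,R)\subset X$, $R\geq2$. Let $T$ be a symmetric nonnegative matrix indexed by $V$. A \emph{walk} $\gamma=(x_0,\dots,x_n)$ has weight $\prod_iT(x_{i-1},x_i)$, and $W_\gamma$ denotes its image in $X$. To a family $\cA$ of walks of the same length we attach the matrix whose $(x,y)$ entry is the total weight of its walks from $x$ to $y$. We write $\|\cA\|$ for the operator norm of this matrix. If $\cA$ is divided into $K$ subfamilies, one of them has norm at least $\|\cA\|/K$.

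\begin{lemma}\label{split}
(a) Suppose that each walk of $\cA$ from $x$ to $y$ has a label in $\cL(x)\cap\cL(y)$, where the sets $\cL(x)$ have at most $K$ elements. Then the walks with some fixed label have norm at least $\|\cA\|/K^2$.

(b) Suppose that each walk of $\cA$ is given a sequence of at most $K$ points, always with the same first term. Then one of the following holds.
\begin{itemize}
\item The walks with some fixed sequence have norm at least $\|\cA\|/2K$.
\item There are a point $p$ and a family of norm at least $\|\cA\|^2/8K^2$, each of whose walks consists of two walks of $\cA$, joined at their origins or at their ends, whose sequences agree up to $p$ and have different next terms.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Number each $\cL(x)$, and fix the numbers of the label in $\cL(x)$ and in $\cL(y)$. The matrices of different labels then occupy disjoint rows and disjoint columns.

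(b) First let $M=\sum M_i$ be a sum of nonnegative matrices, of norm $\mu>0$. Put $D=\sum_{i\neq j}M_i^*M_j$ and $D'=\sum_{i\neq j}M_iM_j^*$. Choose nonnegative unit vectors with $M\zeta=\mu\xi$ and $M^*\xi=\mu\zeta$. Set $\xi_i=M_i\zeta/\mu$ and $\zeta_i=M_i^*\xi/\mu$. These nonnegative vectors add up to $\xi$ and $\zeta$, and
\[
1-\|D\|/\mu^2\leq\sum\|\xi_i\|^2\leq1,\qquad 1-\|D'\|/\mu^2\leq\sum\|\zeta_i\|^2\leq1 .
\]
Summing the inequalities $\langle M_i(\zeta-\zeta_i),\xi-\xi_i\rangle\geq0$ gives
\[
\max\|M_i\|\geq\sum\langle M_i\zeta_i,\xi_i\rangle\geq\mu\sum\|\xi_i\|^2+\mu\sum\|\zeta_i\|^2-\mu .
\]
Therefore
\begin{equation}\label{cs}
\|D\|+\|D'\|\geq\mu(\mu-\max\|M_i\|).
\end{equation}

Now let $a_j$ be the largest norm of a subfamily obtained by fixing the first $j$ terms of the sequence. Then $a_1=\|\cA\|$ and $a_{K+1}=0$, so $a_j-a_{j+1}\geq\|\cA\|/K$ for some $j$. Take a subfamily realizing $a_j$. If the first alternative fails, its walks whose sequence continues have norm at least $a_{j+1}+\|\cA\|/2K$. Divide them according to the next term and apply \eqref{cs}.
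\end{proof}

Say that $\cA'$ is \emph{derived} from $\cA$ if, for some $m\leq C$, its walks are concatenations of $m$ walks of $\cA$ or their reverses, and $\|\cA'\|\geq R^{-C}\|\cA\|^m$. Say that a family \emph{has aperture $\alpha$} if there is a point $p\in B(o,CR)$ such that $a_p(W_\gamma)\geq\alpha$ for all its walks.

\begin{proposition}\label{conc}
From every family one can derive a family of aperture $\infty$. In particular, the sets $\cV(W_\gamma)$ of the derived family have a common vertex.
\end{proposition}

This follows from Lemma \ref{small} below and at most $\pi/\theta$ applications of Lemma \ref{increase}.

\subsection{Widening the aperture}

\begin{lemma}\label{start}
There are $\eta\geq1/CR$ and sets $\cL(x)\subset B(o,CR)$ of size at most $R^C$ such that, for all $x,y\in B(o,R)$, some $p\in\cL(x)\cap\cL(y)$ satisfies $a_p(\{x,y\})\geq\eta$.
\end{lemma}

\begin{proof}
Choose constants $k_1\ll k_2\ll1/\rho$ depending only on $X$. Then choose $\eta$ and $1/M$, with $M$ an integer, to be small multiples of $\rho^2/R$. A \emph{grid point} is a point with coordinates in $\frac1M\Z$. Let $\cL(x)$ be the set of grid points of the closed simplices whose interior meets $[o,x]$.

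Parametrize $[o,x]$ and $[o,y]$ at unit speed by $a(t)$ and $a'(t)$, constant after their ends. Put $s(t)=d(a(t),a'(t))$. Let $t_0$ be the first time when $s=\rho$, or the time when $a$ reaches $x$ if that is earlier. For some $j\in\{0,1,2\}$, no coordinate of $a(t_0)$ lies in $[k_2^j\rho,k_2^{j+1}\rho)$. Suppress the smaller coordinates and round. This gives a point $p\in\cL(x)\cap\cL(y)$ within $Ck_2^j\rho$ of $a(t_0)$ and $a'(t_0)$, whose ball of radius $\kappa=k_2^{j+1}\rho/C$ is conical. If $x$ or $y$ is within $\eps$ of $a(t_0)$, the aperture at $p$ is infinite. Otherwise $s(t_0)=\rho$, and $s$ is convex and nondecreasing up to time $t_0+\eps/2$.

Suppose $s(t_0+k_1\rho)\geq2\rho$. Then $s(t_0+\kappa)\geq\kappa/k_1$. The points at distance $\kappa$ from $p$ on $[p,x]$ and $[p,y]$ are thus at least $\kappa/k_1-Ck_2^j\rho$ apart, and $\angle_p(x,y)\geq1/2k_1$.

Suppose now that $\rho\leq s\leq2\rho$ on $[t_0,t_0+k_1\rho]$. Choose a subinterval $I$ of length $10\rho$ on which $a(t)$ stays $k_1\rho/4$ away from the vertices. The segments $J_t=[a(t),a'(t)]$, $t\in I$, together meet at most one edge $e$.

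Along $J_t$, the function $d(o,\cdot)$ has initial slope at most $-s/2t$, and $d(o,\cdot)+d(x,\cdot)$ is minimal at $a(t)$. By convexity, $d(x,\cdot)$ has slope at least $s/2t$ throughout. Symmetrically, $d(y,\cdot)$ has slope at most $-s/2t$. So $\psi=d(x,\cdot)-d(y,\cdot)$ has slope at least $\rho/R$ on $J_t$, and $\angle_m(x,y)\geq\rho/R$ for all $m\in J_t$.

If every $J_t$ meets $e$, the intersections cover a connected subset of $e$ of diameter at least $6\rho$. It contains a grid point, which belongs to $\cL(x)\cap\cL(y)$.

Otherwise some $J_t$ lies in an open triangle, all of whose grid points belong to $\cL(x)\cap\cL(y)$. Suppose that the aperture is less than $\eta$ at all of them. Along a grid line, the increment of a convex 1-Lipschitz function differs by at most $C/M$ from the Riemann sum of its right derivative. So $\psi$ varies by at most $C(\eta+1/M)$ on the triangle. But it varies by at least $\rho^2/R$ on $J_t$, a contradiction.
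\end{proof}

The next lemma is the main geometric point. Two guides can separate at an arbitrarily small angle. We show that such a separation either leads along the 1-skeleton to a definite aperture, or happens in one of polynomially many places.

\begin{lemma}\label{small}
From every family one can derive a family of aperture $20\theta$.
\end{lemma}

\begin{proof}
All guides in this proof are taken with $\beta=20\theta$. Call $W$ \emph{singular} at $p$ if there is a geodesic from $p$ in the 1-skeleton, of length at most $CR$ and possibly trivial, which ends at its first checkpoint of aperture at least $20\theta$, and whose forward direction lies in $\tau_m(W)$ at all earlier checkpoints $m$. By Lemma \ref{guide}, a set containing a 3-fork at $p$ is singular there.

It suffices to derive a family whose walks are all singular at one point. Indeed, apply Lemma \ref{split}(b) to the checkpoints of these geodesics. Two of them separate along distinct nodes, so by (D1) both alternatives give aperture $20\theta$.

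By Lemmas \ref{start} and \ref{split}(a), we may assume that $a_q(\{x,y\})\geq\eta$ for a fixed $q$ and the extremities $x,y$ of every walk. In each edge of $\Lambda_q$ (a circle without nodes counts as an edge), mark and number at most $C/\eta$ interior points meeting every subinterval of length $\eta/6$. When $a_q(W_\gamma)<20\theta$, choose a marked point $u$ in the middle third of $[\bar x,\bar y]$, and take the guide of $(u;x,y)$ with $W=W_\gamma$. Its legs are at least $\eta/3$.

Consider walks $\gamma,\gamma'$ with a common extremity $x$ and other extremities $y,y'$. Suppose that their guides separate at $p$, in directions $u\neq u'$. Call the pair \emph{bad} if $W=W_\gamma\cup W_{\gamma'}$ is not singular at $p$. We will label the walks at $x$ with at most $R^C$ labels, so that bad pairs get different labels. We can then number the labels, fix these numbers at both extremities, and conclude by Lemma \ref{split}(b).

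\smallskip
\emph{Step 1: the shape of a bad pair.} The tree $\tau_p(W)$ has diameter less than $20\theta$, and $W$ contains no 3-fork at $p$. So $\bar x,\bar y,\bar y'$ lie on an arc. The number of the marked point will be part of the label. Thus if $p=q$ we may assume that $u,u'$ lie in different edges, and there is a node $v$ strictly between them.

If $p\neq q$, the backward direction is $\bar q$. By Lemma \ref{guide}(1), $u\notin[\bar x,\bar y']$ and $u'\notin[\bar x,\bar y]$. The points therefore occur in the order $\bar y,u,\bar x,u',\bar y'$, and $d(u,u')\geq2\eta/3$. On $[u,u']$ the distance to $\bar q$ equals $\pi$ at the ends and is smaller inside. Let $v$ be a point where it takes its minimum $\pi-g$. The germ at $v$ leading to $\bar q$ is a third one, so $v$ is a node, and
\[
d(v,\bar x)<d(v,u)=d(v,u')=g<20\theta .
\]

\emph{Step 2: local colors.} We give each guide a color in $\{0,1,2\}$ at each nonfinal checkpoint $p$, so that a bad pair has different colors where it separates. The color is 0 unless specified below. Suppose that some node $v$, necessarily unique, is within $20\theta$ of $\bar x$.

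If $\bar x\neq v$, the color is 1 when $u$ and $\bar x$ are reached from $v$ by the same germ. In a bad pair this holds for at most one of $u,u'$. It holds for at least one, as otherwise $(v;x,y,y')$ is a 3-fork.

If $\bar x=v$, let $m$ be the first checkpoint of $[p,x]$ at which $\bar x$ is not a node, and number the two germs at $\bar x\in\Lambda_m$. The color is the number of the germ leading to $\bar y$, when this is defined.

To see that these colors differ for a bad pair, follow the guide $\Gamma$ of $(v;y,y')$ for the set $W$. Suppose that its forward direction has so far been a node equal to $\bar x$. The next checkpoint is not final, since $W$ is not singular. There the backward direction $b$ is a node, and $d(b,\bar x)\geq\pi$. Let $v'$ be the forward direction. By (D2), the two geodesics of Lemma \ref{guide}(2) have no node within $20\theta$ of $v'$, except possibly $v'$. So $\bar x$ is not reached from $v'$ by either of their germs. A third germ would give a 3-fork and make $W$ singular at $p$. Hence $\bar x=v'$. As $\Gamma$ must leave the 1-skeleton, it follows $[p,x]$ to $m$. There $(\bar x;y,y')$ is a 2-fork, and the colors differ.

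\smallskip
\emph{Step 3: the location of a bad pair.} Let $H(x)$ be the union of the geodesics in the 1-skeleton, of length at most $CR$, which start on $[q,x]$ and whose direction always makes an angle less than $20\theta$ with $\bar q$. By (D1) such a geodesic has at most one way to start or to continue at any point. So $H(x)$ lies in a union of at most $CR^2$ edges. We claim that $p\in H(x)$ for a bad pair with $p\neq q$.

Follow again the guide $\Gamma$ of $(v;y,y')$. We show that, until $\Gamma$ meets $[q,x]$, its forward direction $v$ satisfies the following at each checkpoint:
\begin{itemize}
\item[$(*)$] the points $\bar q,\bar y,\bar y'$ are reached from $v$ by distinct germs; $\bar x$ is not reached by the germ of $\bar q$; and $d(v,\bar x)<\pi-d(v,\bar q)<20\theta$.
\end{itemize}
This holds at $p$ by Step 1. Assume it at a checkpoint $m$. Along the next step put $g=\pi-\ell_q$ and $a=\ell_x$, with $a=0$ if $\bar x=v$. The function $g$ is positive and nonincreasing. If $a=g$ somewhere, the path from $\bar q$ through the backward direction to $\bar x$ is reduced of length $\pi$, and we have met $[q,x]$.

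So assume that $a<g$ at the next checkpoint. It is not final, since $W$ is not singular at $p$. Let $b$ and $v'$ be its backward and forward directions. If $d(\bar q,\bar x)\geq\pi$, we have met $[q,x]$. Otherwise $[\bar q,\bar x]$ avoids $b$, because $g+d(b,\bar x)>\pi$. As $\bar q$ is interior to an edge issuing from the node $b$, the path $[b,\bar q]\cup[\bar q,\bar x]$ is reduced. Append $[\bar x,v']$ and reduce. We get a path $Q$ from $b$ through $\bar q$ to $v'$, of length $|Q|<\pi+40\theta$.

The path $Q$ leaves $b$ by a germ different from those of the two geodesics of Lemma \ref{guide}(2). If its common final segment with one of them has length $\delta\geq0$, then $|Q|=\pi+2\delta$ by (D3). Now $\delta=0$ for at least one of the two. Hence $|Q|=\pi$, and $\delta=0$ for both. So $\bar q$ is reached from $v'$ by a third germ, at distance $\pi-g$. The point $\bar x$ is not reached by that germ, as this would give a 3-fork. Thus $[\bar q,\bar x]$ passes through $v'$, and $d(v',\bar x)<g$. This proves $(*)$.

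Since $\Gamma$ is finite, it meets $[q,x]$. Running it backwards from that point shows that $p\in H(x)$.

\smallskip
\emph{Step 4: the labels.} Fix an $\eta/20$-net of $H(x)$ of size at most $R^C$. The label of a walk consists of the number of its marked point, its color at $q$ and, if its guide has a nonfinal checkpoint in $H(x)$:
\begin{itemize}
\item the index $i$ of the last such checkpoint;
\item a point of the net within $\eta/20$ of that checkpoint;
\item the colors at the checkpoints of index between $i-N$ and $i$.
\end{itemize}
Suppose that a bad pair has equal labels. By Steps 2 and 3 it separates at an index less than $i-N$, and not at $q$. Its two checkpoints of index $i$ are then at distance greater than 1 from $p$, in directions at least $2\eta/3$ apart. So they are more than $\eta/2$ apart, a contradiction.
\end{proof}

\begin{lemma}\label{increase}
From a family of aperture $\alpha\geq20\theta$ one can derive a family of aperture $\alpha+\theta$.
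\end{lemma}

\begin{proof}
Let $p$ be the given point. Put $A=(\alpha-3\theta)/2$ and $\beta=\alpha+\theta=2A+4\theta$. Divide each edge of $\Lambda_p$ into an even number of pieces of length between $2\theta$ and $3\theta$. Color the division points alternately, all nodes having the same color.

When $a_p(W_\gamma)<\beta$, take two points of $W_\gamma$ at angle at least $\alpha$, and a division point nearest to the midpoint of their arc. This is a 2-fork with legs at least $A$. At the cost of a factor 2, all these division points have the same color, so distinct ones are at least $4\theta$ apart.

Apply Lemma \ref{split}(b) to the guides. The first alternative proves the lemma. In the second, consider two guides separating at $p'$ in directions $u,u'$, and suppose that the union $W$ of the two walks has aperture less than $\beta$ there. In the tree $\tau_{p'}(W)$, each fork has a leg pointing away from the direction of the other. Hence $2A+d(u,u')<\beta$, that is, $d(u,u')<4\theta$.

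So $p'\neq p$, and by Lemma \ref{guide}(1) the point $u'$ is not on the arc of the first fork. Let $v$ be its projection to that arc. The two points of the first fork, and a point of the second lying beyond $u'$, form with $v$ a 3-fork with legs at least $A-4\theta>0$.

Apply Lemma \ref{split}(b) to the guides of these 3-forks, with the same $\beta$. They separate along distinct nodes. At such a point the aperture is at least $2(A-4\theta)+100\theta>\beta$. So both alternatives prove the lemma.
\end{proof}

\subsection{The convolution inequality}
Constants may now depend on all the data of Theorem \ref{th1}. Let $P$ be an increasing polynomial as in (2). Let $f\geq0$ be symmetric and finitely supported on elements of length at most $r$, with $r\geq1$. Let $n_0\geq2$ bound the length of the walks produced from walks of length 1 by applying Proposition \ref{conc} successively in $X_1,\dots,X_k$. Put
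\[
V=\bigcup_{j\leq n_0}\operatorname{supp}f^{*j},\qquad T(x,y)=f(x^{-1}y),\qquad\lambda=\|T\|_{\ell^2(V)\to\ell^2(V)} .
\]
Map $V$ to $X_i$ by $x\mapsto xo_i$, so that we may take $R=Cr$. For a walk $\gamma$ in $G$, let $\cV(\gamma)$ be the product of its sets $\cV$ in the $k$ factors. These sets only grow under concatenation. So we obtain $n\leq n_0$, a vertex $v$, and a family $\cA$ of walks of length $n$, all with $v\in\cV(\gamma)$, such that
\begin{equation}\label{lower}
\|\cA\|\geq R^{-C}\lambda^n .
\end{equation}

Let $H$ be the stabilizer of $v$. Let $\Sigma\subset V$ represent the cosets $Hx$ which meet $V$. For $a,b\in\Sigma$ and $h\in H$, let $F_{ab}(h)$ be the total weight of the walks $\gamma$ of length $n$ in $G$ from $a$ to $hb$ with $v\in\cV(\gamma)$. The $(ha,h'b)$ entry of the matrix of $\cA$ is at most $F_{ab}(h^{-1}h')$, and $F_{ab}$ is supported on elements of length at most $3n_0r$. Hence
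\[
\|\cA\|^2\leq P(3n_0r)^2\sum_{a,b}\|F_{ab}\|_2^2 .
\]
Bound one factor $F_{ab}(h)$ by $f^{*n}(a^{-1}hb)$, and translate the walks in the other factor by $a^{-1}$. This gives
\[
\sum_{a,b}\|F_{ab}\|_2^2\leq\sum_{\gamma=(e,x_1,\dots,x_n)}\mathrm{weight}(\gamma)\,f^{*n}(x_n)\,\#\{a\in\Sigma: a^{-1}v\in\cV(\gamma)\}.
\]
The vertices $a^{-1}v$ are distinct. By Lemma \ref{hull},
\begin{equation}\label{upper}
\|\cA\|\leq R^C\|f^{*n}\|_2\leq R^C\lambda^{n-1}\|f\|_2 ,
\end{equation}
where the last inequality holds because $f,\dots,f^{*n}$ are supported in $V$.

Comparing \eqref{lower} and \eqref{upper}, we get $\lambda\leq(Cr)^D\|f\|_2$ for constants $C,D$. In particular $\|f*f\|_2\leq(Cr)^D\|f\|_2^2$. Apply this inequality to the powers $f^{*2^i}$. The convolution norm of $f$ is then
\[
\lim_{j\to\infty}\|f^{*2^j}\|_2^{2^{-j}}\leq\|f\|_2\prod_{i\geq0}(2^iCr)^{D2^{-i-1}}=(2Cr)^D\|f\|_2 .
\]
A general $f$ is dominated by $g\mapsto|f(g)|+|f(g^{-1})|$. Theorem \ref{th1} follows.

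\section{Some applications to Artin groups}

\begin{proof}[Proof of Corollary \ref{c2}]
Property RD passes to finitely generated subgroups and to finite extensions \cite{Jol}. For $T\subset S$ there is a map $\rho:A\to A_T$ which is $A_T$-equivariant on the left and 1-Lipschitz for the word metrics. This is the retraction of Godelle--Paris and Charney--Paris \cite{GP,CP}. Given $g\in A$, put $k=g\rho(g^{-1})$. For $h\in gA_Tg^{-1}$ we have
\[
|k^{-1}hk|_T=d\big(\rho(g^{-1}),\rho(g^{-1}h)\big)\leq|h|_S .
\]
So if $A_T$ has property RD, all its conjugates have it for the length of $A$, with the same polynomial.

(1) If $m_{st}=\infty$, then $A$ is an amalgam of $A_{S\setminus\{s\}}$ and $A_{S\setminus\{t\}}$. Apply Theorem \ref{th1} to the Bass--Serre tree and use induction on $|S|$.

(2) Goldman \cite{Gol} constructs an action of $A$ on a 2-complex in which each vertex stabilizer is conjugate to some $A_{S_i}$, or to some $A_T$ of finite type with $|T|\leq2$. The latter groups have property RD \cite{CHR}, so Theorem \ref{th1} applies.

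(3) The group $VB_n$ has a finite index subgroup which is an Artin group \cite{GP}. Its generators $\delta_{ij}$ are indexed by ordered pairs of distinct elements of $\{1,\dots,n\}$. The label is 2 for disjoint pairs, 3 for $\delta_{ij},\delta_{jk}$ with $i\neq k$, and $\infty$ otherwise. A set $T$ with no label $\infty$ is thus a disjoint union of oriented paths and cycles. So $A_T$ is a product of Artin groups of types $A$ and $\tilde A$, and it embeds in a braid group \cite{KP}. We conclude by \cite{BM} and (1).
\end{proof}

\section{Mesoscopic rank}\label{s5}

In a complex of dimension $d$, a \emph{flat} is an isometrically embedded copy of $\R^d$, and a \emph{flat ball} is an isometrically embedded ball of $\R^d$. Following \cite{BPrd,BP}, a CAT(0) complex has \emph{exponential mesoscopic rank} at $O$ if $\varphi_O$ tends to infinity exponentially fast. A group has this property if it acts properly and cocompactly on such a complex.

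As in \cite{BP}, we obtain flat balls by branching off a flat in two disjoint caps. The obstruction to extending them is different. It comes from subsurface projections rather than from an inspection of links, and so it does not depend on the complex.

\section{Proof of Theorem \ref{meso}}

View $B_n$ as the mapping class group of a punctured disk. Let $c_k$ be the curve around the first $k$ punctures. Put $\delta_k=\sigma_1\cdots\sigma_{k-1}$, so that $t_k=\delta_k^k$ is the twist about $c_k$. Let $H=\langle B_4,t_5,\dots,t_n\rangle$.

\subsection{The complexes $Y_n$}
The \emph{atoms} of $B_n$ are the braids $\tau_{ab}=w\sigma_{b-1}w^{-1}$, where $a<b$ and $w=\sigma_a\cdots\sigma_{b-2}$. They are permuted by conjugation by $\delta_n$. The vertex set of $Y_n$ is $B_n$. Its maximal simplices are the chains from $g$ to $g\delta_n$ given by $n-1$ successive right multiplications by atoms. Each is metrized as the orthoscheme with vertices $0,e_1,e_1+e_2,\dots$ \cite{Brady,BMc}. The next lemma replaces the CAT(0) property.

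\begin{lemma}\label{sandwich}
In both cases of Theorem \ref{meso} there are 1-Lipschitz maps $\iota:Z\to Y$ and $\beta:Y\to\Delta$, where $Z$ and $\Delta$ are CAT(0) complexes of dimension $n-1$, such that:
\begin{enumerate}
\item $\iota$ is equivariant for a proper semisimple action of $H$ on $Z$;
\item $\beta$ is equivariant for a semisimple action of $B_n$ on $\Delta$;
\item both maps are isometric on every flat ball.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (a) take $Z=Y=\Delta$. In case (b), triangulate $Y_k\times\R$ by orthoschemes, with vertex set $B_k\times\Z$. Map it to $Y_{k+1}$ by
\[
(g,j)\mapsto g\delta_k^{-j}\delta_{k+1}^j .
\]
Multiplying $g$ on the right by an atom, or increasing $j$ by 1, multiplies the image by an atom. Passing to $(g\delta_k,j+1)$ multiplies it by $\delta_{k+1}$. So the map is simplicial and isometric on simplices. It is injective, since no nontrivial power of $\delta_{k+1}$ lies in $B_k$. It is $B_k$-equivariant, and $t_{k+1}$ acts by $(g,j)\mapsto(g\delta_k^{k+1},j+k+1)$. Iterating, we get an $H$-equivariant simplicial embedding $\iota$ of $Z=Y_4\times\R^{n-4}$ in $Y_n$.

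Let $\Delta$ be the extended building of $\mathrm{GL}_{n-1}(\Q((t)))$. Its vertices are the lattices, and its maximal simplices are the orthoschemes given by complete flags from a lattice $L$ to $tL$. Let $L$ have basis $\alpha_1,\dots,\alpha_{n-1}$. Let $E$ be the bilinear form whose only nonzero coefficients are $E(\alpha_i,\alpha_i)=1$ and $E(\alpha_i,\alpha_{i+1})=-1$. In the reduced Burau representation,
\[
\tau_{ab}(x)=x-\big(E(\alpha,x)+tE(x,\alpha)\big)\alpha,\qquad\alpha=\alpha_a+\dots+\alpha_{b-1}.
\]
For $b=a+1$ this is the definition, and the general case follows by induction on $b-a$. One computes $\delta_n\alpha_i=t\alpha_{i+1}$ for $i<n-1$, and $\delta_n\alpha_{n-1}=-t\sum\alpha_i$. So $\delta_nL=tL$. The lattice $\tau_{ab}L$ has colength 1 in $L$, and its image in $L/tL$ is the kernel of $E(\alpha,\cdot)$. Thus $g\mapsto gL$ defines a simplicial map $\beta$, isometric on simplices.

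Distinct atoms give distinct lattices. If two maximal simplices of $Y_n$ share a facet, their remaining vertices either have the form $g\tau,g\tau'$ for distinct atoms, or have different exponent sums. In both cases their images differ. So $\beta$ and $\beta\iota$ send geodesics avoiding the codimension 2 skeleton to local geodesics, hence to geodesics of $\Delta$. Almost every segment of a flat ball avoids that skeleton, and (3) follows. Simplicial isometries of $Z$ and $\Delta$ are semisimple \cite{Bri}.
\end{proof}

\subsection{Two trees of flats}
Let $W_2$ be the four-holed sphere bounded by $c_3$, and let $W_3$ be the one between $c_2$ and $c_4$. For $i=2,3$, let $F_i\subset B_4$ be the free group generated by $t_i$ and the twist about a curve of $W_i$ meeting $c_i$ twice. It acts on the Farey tessellation of $W_i$ as the congruence subgroup of level 2. Let $N_i$ be the group of pure braids supported outside the interior of $W_i$, boundary twists included. It commutes with $F_i$, and $N_iF_i$ has finite index in the stabilizer of $W_i$. Put
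\[
A=\langle t_2,\dots,t_n\rangle\simeq\Z^{n-1},\qquad A_i=\langle t_k:k\neq i\rangle\subset N_i .
\]

By the flat torus theorem \cite[II.7]{BH}, the set $\Min(A_i)\subset Z$ splits as $\R^{n-2}\times T_i$, and $F_i$ acts by translations on the first factor. For dimension reasons $T_i$ is an $\R$-tree \cite{Kl}. The group $F_i$ acts freely and discretely on it, so its minimal subtree covers a finite graph of rank 2. Likewise $\Pi=\Min(A)$ is a single flat, equal to $\R^{n-2}\times\mathrm{axis}(t_i)$ for both values of $i$.

Choose $\phi_i\in[F_i,F_i]$ acting hyperbolically on the Farey tessellation, and let $\Pi_i=\R^{n-2}\times\mathrm{axis}(\phi_i)$. In coordinates on $\Pi_i$ we have $\phi_i(u,t)=(u,t+\ell_i)$. We put the origin of the axis on the line of $T_i$ going from the repelling end of $t_i$ to the attracting end of $\phi_i$. We identify $\Pi$ and $\Pi_i$ with their images in $Y$.

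Identify $Y$ coarsely with $B_n$, and let $\pi_i$ be the subsurface projection to the Farey graph of $W_i$. It is coarsely Lipschitz, $F_i$-equivariant and $N_i$-invariant. We use two facts about the mapping class group of the $(n+1)$-punctured sphere. They carry over to $B_n$, which is virtually a product with its center. There is a constant $K$ such that:
\begin{itemize}
\item[(MM)] (Masur--Minsky \cite{MM}.) If $d(\pi_ix,\pi_iy)>K$, then some $K$-quasi-geodesic from $x$ to $y$ has a subpath within $K$ of $N_iF_i$, whose ends project within $K$ of $\pi_ix$ and $\pi_iy$.
\item[(B)] (Behrstock \cite{Beh}.) For every $x$, we have $d(\pi_2x,c_2)\leq K$ or $d(\pi_3x,c_3)\leq K$.
\end{itemize}

\begin{lemma}\label{prop}
Let $M\geq1$, and let $s$ be large in terms of $M$. Let $a\in A$, and let $E$ be a flat of $Y$ containing the points $p_-=a(u,0)$ and $p_+=a(u,2s)$ of $a\Pi_i$. If $x\in E$ satisfies $d(x,p_+)\leq Ms$ and $\langle x-p_+,p_+-p_-\rangle\geq0$, then $d(\pi_ix,c_i)>K$.
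\end{lemma}

\begin{proof}
We show that this distance grows linearly with $s$. As $A$ fixes $c_i$ and $W_i$, we may assume $a=1$. We drop the index $i$ and put $o=(0,0)\in\Pi_i$.

Take a Farey edge $e$ crossing the axis of $\phi$. Replacing $\phi$ by a power, we may assume that the nested edges $\phi^je$ have no common endpoint. For a Farey vertex $v$, let $h(v)$ be the largest $j$ such that $v$ is on the closed attracting side of $\phi^je$. This function is 1-Lipschitz. Write $h(y)=h(\pi y)$. Then $h(u,t)=t/\ell+O(1)$ on $\Pi_i$.

There is $K'$ such that, for all $y,y'\in Y$ and $j\in\Z$,
\begin{equation}\label{contract}
h(y)\geq j+K',\quad h(y')\leq j-K'\quad\Longrightarrow\quad d(y,N\phi^jo)\leq K'd(y,y')+K'.
\end{equation}
Indeed, along the subpath given by (MM), the $F$-coordinate moves by bounded steps in the tree dual to the Farey tessellation, from one side of $\phi^je$ to the other. Since $F$ acts properly on this tree, the coordinate passes within bounded distance of $\phi^j$.

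Next, in $\Delta$ we have $\Min(\phi)=\R\times\Delta'$, where the first coordinate extends the coordinate $t$ of $\beta(\Pi_i)$. Each $g\in N$ acts on this coordinate by a translation, which we claim is trivial. This is clear if $g$ is elliptic. If $g$ is hyperbolic, then $F$ acts by translations on the line factor of $\Min(g)$, so $\phi\in[F,F]$ acts trivially on it. Thus $g$ moves an axis of $\phi$ orthogonally to itself, which proves the claim. Consequently, if $j\ell\leq s$, every point of $\beta(N\phi^jo)$ is at least as close to $\beta(p_-)$ as to $\beta(p_+)$.

Suppose that $h(x)<s/2\ell$. Cut $[p_+,x]$ into $m$ equal pieces, where $m>2K'M(M+1)$ is fixed. For $s$ large, one piece $[y,y']$ satisfies the hypothesis of \eqref{contract} with some $j\leq s/\ell$. As $\beta$ is 1-Lipschitz, and isometric on $E$, we get
\[
d(y,p_-)-d(y,p_+)\leq2K'Ms/m+2K'<s/(M+1)+2K'.
\]
But $d(y,p_-)^2\geq d(y,p_+)^2+4s^2$ in $E$, so the left side is at least $2s/(M+1)$. This is absurd for $s$ large. Hence $h(x)\geq s/2\ell$.
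\end{proof}

\subsection{Exponential mesoscopic rank}
Take any point $O\in\Pi$ as origin. Let $\nu_i$ be the unit vector of $\Pi$ orthogonal to the translations of $A_i$, oriented by $t_i$. The vectors $\nu_2,\nu_3$ are linearly independent. So there is $\kappa\in(0,1)$ such that the caps
\[
C_i=\{x\in B:\langle x,\nu_i\rangle\geq(1-\kappa)r\}
\]
of the ball $B=B(O,r)\subset\Pi$ are disjoint. Put $s=\kappa r/4$, with $r$ large.

Parametrize $\mathrm{axis}(t_i)\subset T_i$ by $\langle\cdot,\nu_i\rangle$. For a suitable power $a_i$ of $t_i$, there are geodesics $\gamma_i:[-r,r]\to T_i$ which:
\begin{itemize}
\item follow $\mathrm{axis}(t_i)$ at least until time $(1-\kappa)r$;
\item a bounded time later, traverse the segment $[0,2s]$ of $a_i\,\mathrm{axis}(\phi_i)$;
\item then continue arbitrarily in the minimal subtree, for a time at least $s$.
\end{itemize}
There are at least $e^{cr}$ of them, for some $c>0$.

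Define $\Phi:B\to Z$ as the inclusion outside the caps, and by $(u,t)\mapsto(u,\gamma_i(t))$ on $C_i$. It is an isometric embedding on each of the open sets $B\setminus C_2$ and $B\setminus C_3$, which cover $B$. Since $Z$ is CAT(0), it is an isometric embedding, and so is $\iota\Phi$. All these embeddings agree near $O$, so different choices give different flat balls.

Suppose that $\iota\Phi(B)$ lies in a flat $E$. Identify $E$ with $\Pi$ so that $\iota\Phi$ is the inclusion. Let $x$ be the point in the span of $\nu_2,\nu_3$ with $\langle x,\nu_2\rangle=\langle x,\nu_3\rangle=r$. For each $i$, Lemma \ref{prop} applies to $x$ and two points of the ray $\R_+\nu_i$, with $M$ independent of $r$. It gives $d(\pi_ix,c_i)>K$ for both $i$, contradicting (B). Hence $\varphi_O(r)\geq e^{cr}$.

In case (b) the flat $\Pi$ has top dimension, so it is a subcomplex and contains a vertex. Since $B_n$ is transitive on vertices, Theorem \ref{meso} is proved.

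\begin{thebibliography}{99}
\bibitem{BPrd} S. Barr\'e, M. Pichot, \emph{Intermediate rank and property RD}, arXiv:0710.1514.
\bibitem{BP} S. Barr\'e, M. Pichot, \emph{The 4-string braid group $B_4$ has property RD and exponential mesoscopic rank}, arXiv:0809.0645.
\bibitem{Beh} J. Behrstock, \emph{Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. 10 (2006).
\bibitem{BM} J. Behrstock, Y. Minsky, \emph{Centroids and the rapid decay property in mapping class groups}, J. London Math. Soc. 84 (2011).
\bibitem{Brady} T. Brady, \emph{A partial order on the symmetric group and new $K(\pi,1)$'s for the braid groups}, Adv. Math. 161 (2001).
\bibitem{BMc} T. Brady, J. McCammond, \emph{Braids, posets and orthoschemes}, Algebr. Geom. Topol. 10 (2010).
\bibitem{Bri} M. Bridson, \emph{On the semisimplicity of polyhedral isometries}, Proc. Amer. Math. Soc. 127 (1999).
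\bibitem{BH} M. Bridson, A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem{CP} R. Charney, L. Paris, \emph{Convexity of parabolic subgroups in Artin groups}, Bull. London Math. Soc. 46 (2014).
\bibitem{Chat} I. Chatterji, \emph{Introduction to the rapid decay property}, arXiv:1604.06387.
\bibitem{CG} I. Chatterji, F. Gautero, \emph{Distortion in graphs of groups and rapid decay classification of 3-manifold groups}, preprint.
\bibitem{CHR} L. Ciobanu, D. Holt, S. Rees, \emph{Rapid decay and Baum--Connes for large type Artin groups}, arXiv:1203.1198.
\bibitem{DS} C. Dru\c tu, M. Sapir, \emph{Relatively hyperbolic groups with rapid decay property}, arXiv:math/0405500.
\bibitem{Gar} \L. Garncarek, \emph{Property of rapid decay for extensions of compactly generated groups}, Publ. Mat. 59 (2015).
\bibitem{GP} E. Godelle, L. Paris, \emph{$K(\pi,1)$ and word problems for infinite type Artin--Tits groups, and applications to virtual braid groups}, Math. Z. 272 (2012).
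\bibitem{Gol} K. Goldman, \emph{The $K(\pi,1)$ conjecture and acylindrical hyperbolicity for relatively extra-large Artin groups}, Algebr. Geom. Topol. 24 (2024).
\bibitem{HKS} T. Haettel, D. Kielak, P. Schwer, \emph{The 6-strand braid group is CAT(0)}, Geom. Dedicata 182 (2016).
\bibitem{Jeong} S. G. Jeong, \emph{The seven-strand braid group is CAT(0)}, arXiv:2009.09350.
\bibitem{Jol} P. Jolissaint, \emph{Rapidly decreasing functions in reduced $C^*$-algebras of groups}, Trans. Amer. Math. Soc. 317 (1990).
\bibitem{KP} R. Kent, D. Peifer, \emph{A geometric and algebraic description of annular braid groups}, Internat. J. Algebra Comput. 12 (2002).
\bibitem{Kl} B. Kleiner, \emph{The local structure of length spaces with curvature bounded above}, Math. Z. 231 (1999).
\bibitem{MTY} Q. Ma, S. Tiwari, G. Yu, \emph{Decay rate and the Baum--Connes conjecture for high rank cocompact lattices}, arXiv:2612.24252.
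\bibitem{MM} H. Masur, Y. Minsky, \emph{Geometry of the complex of curves II: hierarchical structure}, Geom. Funct. Anal. 10 (2000).
\bibitem{RRS} J. Ramagge, G. Robertson, T. Steger, \emph{A Haagerup inequality for $\tilde A_1\times\tilde A_1$ and $\tilde A_2$ buildings}, Geom. Funct. Anal. 8 (1998).
\end{thebibliography}

\end{document}
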